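\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\Wrm}{\mathrm{W}}
\newcommand{\Lrm}{\mathrm{L}}
\newcommand{\Crm}{\mathrm{C}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\ONE}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\cof}{cof}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}

\begin{document}

\title[The sharp growth exponent for lower semicontinuity]{The sharp growth exponent for lower semicontinuity of quasiconvex integrals in BV and Sobolev spaces}
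\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\ge0$ be a quasiconvex integrand on $\R^{m\times d}$ with growth of order $q$. By theorems of Fonseca \& Mal\'y and of Kristensen, $\int f(\nabla u)\dd x$ is lower semicontinuous along $\Wrm^{1,q}$-sequences that converge weakly in $\Wrm^{1,p}$ (weakly* in $\BV$ if $p=1$), provided that $q<dp/(d-1)$. We prove that this exponent is sharp for all $d\ge2$ and $p\ge1$: once $m$ exceeds a dimensional constant, lower semicontinuity fails for every $q>dp/(d-1)$. We also prove that it holds at $q=dp/(d-1)$, except possibly when $(d,p)=(2,1)$. Finally, we show that the singular term in the classical $\BV$-lower semicontinuity theorem cannot be kept for any $q>1$. The counterexamples come from a rigidity estimate, which produces approximate null Lagrangians that vanish near the origin.
\end{abstract}

\maketitle

\section{Introduction}

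This paper determines how fast a quasiconvex integrand may grow if its integral is to remain lower semicontinuous along sequences that are bounded only in $\Wrm^{1,p}$ or in $\BV$. We consider quasiconvex functions $f\colon\R^{m\times d}\to\R$ with
\begin{equation}\label{eq:growth}
 0\le f(A)\le C(1+|A|^q),\qquad A\in\R^{m\times d},
\end{equation}
and prove the following result:

\begin{theorem}\label{thm:main}
Let $d\ge2$, let $\Omega\subset\R^d$ be nonempty, bounded and open, and let $1\le p,q<\infty$.
\begin{itemize}
\item[(i)] Let $q\le dp/(d-1)$ and $(d,p,q)\ne(2,1,2)$, and let $m$ be arbitrary. If $f$ is quasiconvex and satisfies~\eqref{eq:growth}, then
\begin{equation}\label{eq:lsc}
 \int_\Omega f(\nabla u)\dd x\le\liminf_{j\to\infty}\int_\Omega f(\nabla u_j)\dd x
\end{equation}
whenever $(u_j)\subset\Wrm^{1,q}(\Omega;\R^m)$, $u_j\to u$ in $\Lrm^1$, and $\sup_j\|\nabla u_j\|_{\Lrm^p}<\infty$. For $p=1$ the limit lies in $\BV$, and $\nabla u$ is its approximate gradient.
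\item[(ii)] Let $q>dp/(d-1)$ and $m\ge m_0$, where $m_0$ depends only on $d$. Then there are a quasiconvex $f$ satisfying~\eqref{eq:growth} and a sequence $(u_j)\subset\Crm^\infty(\R^d;\R^m)$ with $u_j\rightharpoonup0$ in $\Wrm^{1,p}(\Omega;\R^m)$ such that
\[
 \limsup_{j\to\infty}\int_\Omega f(\nabla u_j)\dd x<\int_\Omega f(0)\dd x.
\]
\end{itemize}
\end{theorem}

For $q\le p$, inequality~\eqref{eq:lsc} is the classical theorem of Morrey, Meyers and Acerbi \& Fusco~\cite{Mor,Mey,AF}; in $\BV$ see~\cite{ADM,FMu}. The problem for $q>p$ arises in nonlinear elasticity and goes back to Ball \& Murat~\cite{BM} and Marcellini~\cite{Mar}. Fonseca \& Mal\'y~\cite{FMa} proved~\eqref{eq:lsc} for $p>1$ and $q<dp/(d-1)$. Kristensen treated $p=1$ in the same range~\cite{Kri98} and, for $p>1$, integrands with $f(A)=o(|A|^{dp/(d-1)})$~\cite{Kri97}. So only the endpoint is new in part~(i). These results underlie the theory of relaxed minimizers of quasiconvex problems~\cite{Sch,GK}; see~\cite{BK} for a survey.

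The main contribution is part~(ii). The exponent $dp/(d-1)$ enters the known proofs through an extension from spheres, and there were reasons to suspect that it is an artifact of this method. Under structure conditions on $f$, or under additional bounds on the $u_j$, one can reach the range $q<p+1$, which is larger if $p<d-1$; see~\cite{FMar,Mal94,Son13}. For polyconvex integrands and $p>1$, the condition $p\ge d-1$ suffices regardless of growth~\cite{CDM}. To our knowledge, the only obstruction known so far is Mal\'y's example~\cite{Mal93} for $|\det\nabla u|$ with $p<d-1$. Applied to minors of order $k\le\min\{m,d\}$, it gives counterexamples if $p<k-1$ and $q\ge k$. This says nothing if $q\le p+1$ or $p\ge d-1$. In particular it does not cover $d=2$, nor growth below cubic in $\BV$.

For $q=1$ more than~\eqref{eq:lsc} is true in $\BV$: the singular term
\begin{equation}\label{eq:sing}
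 \int_\Omega f^\infty\Bigl(\frac{\mathrm dD^su}{\mathrm d|D^su|}\Bigr)\dd|D^su|,
 \qquad f^\infty(A):=\limsup_{t\to\infty}\frac{f(tA)}t,
\end{equation}
may be added on the left-hand side. This is the theorem of Ambrosio \& Dal Maso~\cite{ADM} and Fonseca \& M\"uller~\cite{FMu}. Rindler~\cite{Rin} gave a proof based on rigidity, and the theory for linear growth has since been carried much further, see for instance~\cite{DPR,GR}. Soneji~\cite{Son14} obtained the term~\eqref{eq:sing} for $q<d/(d-1)$, assuming that $f^\infty$ is finite in certain rank-one directions determined by $u$. Our second result shows that some such assumption is needed as soon as $q>1$.

\begin{theorem}\label{thm:singular}
Let $d$ and $\Omega$ be as above and let $q>1$. There exist $m\in\N$, a quasiconvex $f$ satisfying~\eqref{eq:growth}, and smooth maps $u_j$ converging weakly* in $\BV(\Omega;\R^m)$ to some $u$, such that the term~\eqref{eq:sing} is positive and finite, and yet
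\[
 \lim_{j\to\infty}\int_\Omega f(\nabla u_j)\dd x=\int_\Omega f(\nabla u)\dd x<\infty.
\]
\end{theorem}

For $d\ge3$ and general quasiconvex integrands there are therefore three regimes in $\BV$. The full lower bound holds for $q=1$. Only its absolutely continuous part survives for $1<q\le d/(d-1)$. Even that part fails for $q>d/(d-1)$.

The counterexamples move energy out of the domain. A null Lagrangian is a natural means of transport, since it is negative in one place and positive by the same total amount in another. But a minor with a large coefficient is already large on small matrices, and so violates~\eqref{eq:growth}. Our key step is to construct substitutes that \emph{vanish near the origin}. We exhibit a compactly supported map $\Psi$ that is rigid in the following sense: if the gradient of a map takes its values in $\nabla\Psi(\R^d)$ or in a small ball, and if a piece of the core of $\Psi$ appears somewhere, then a rescaled copy of the whole core appears. Consequently every function of mean zero on the core acts as a null Lagrangian, up to a penalty that vanishes on $\nabla\Psi$ and near the origin.

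A cascade of copies of $\Psi$ then concentrates a unit amount of energy in a ball of radius $\rho$. The energy density $\rho^{-d}$ is compatible with~\eqref{eq:growth} if the gradient there has size $G\approx\rho^{-d/q}$. A chain of further copies carries this energy to $\partial\Omega$ through a tube of radius $\rho$. The tube contributes $G^p\rho^{d-1}$ to $\int|\nabla u|^p$, and this tends to zero precisely when $q>dp/(d-1)$.

Thin tubes appear already in~\cite{Mal93}. The construction of quasiconvex functions from elliptic estimates and truncation is due to \v Sver\'ak~\cite{Sve}, Zhang~\cite{Zha} and M\"uller~\cite{Mul}, and Lemma~\ref{lem:epsreg} below is in the spirit of the metastability estimates of Ball \& James~\cite{BJ}. In~\cite{Rin} rigidity serves to prove lower semicontinuity; here it serves to disprove it.

Section~\ref{sc:setup} fixes notation and lists the tools we quote. The rigidity of $\Psi$ is proved in Section~\ref{sc:rigidity} and turned into localized null Lagrangians in Section~\ref{sc:local}. Both theorems are proved in Section~\ref{sc:lsc}, which ends with the cases that remain open.

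\section{Setup}\label{sc:setup}

\subsection{Notation}
Balls $B(x,r)$ are open, $B_r:=B(0,r)$, and $tB$ is the ball concentric with $B$ and $t$ times as large. Matrices carry the Frobenius norm, and $e_1,e_2,\dots$ are the standard basis vectors. A \textbf{test map} is a compactly supported Lipschitz map on $\R^d$. For the basic facts on $\BV$ we refer to~\cite{AFP}.

\subsection{Quasiconvexity}
Let $D:=(0,1)^d$. A continuous $f\colon\R^{m\times d}\to\R$ is \textbf{quasiconvex} if $f(A)\le\int_Df(A+\nabla\phi)\dd x$ for all $A$ and all $\phi\in\Wrm_0^{1,\infty}(D;\R^m)$. One may replace $D$ by a ball, taking averages, and under~\eqref{eq:growth} one may allow $\phi\in\Wrm^{1,q}_0$. If $h$ is continuous and bounded below, then its \textbf{quasiconvex envelope}
\begin{equation}\label{eq:envelope}
 Qh(A):=\inf\Bigl\{\int_Dh(A+\nabla\phi)\dd x:\phi\in\Wrm_0^{1,\infty}(D;\R^m)\Bigr\}
\end{equation}
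is quasiconvex and satisfies $\inf h\le Qh\le h$; see~\cite{Dac}.

We call a continuous function $H$ with $H(0)=0$ \textbf{quasiconvex at zero} if $\int_{\R^d}H(\nabla\phi)\dd x\ge0$ for all test maps $\phi$. This property is preserved under locally finite sums, under $H\mapsto aH(\,\cdot\,/G)$ with $a,G>0$, and under adding rows on which $H$ does not depend.

\subsection{Analytic tools}
We use the following known results.

\smallskip\noindent(T1) The centered maximal function satisfies $|\{\Mcal P>\delta\}|\le C\delta^{-1}\|P\|_{\Lrm^1}$. Integrating over the levels gives Kolmogorov's inequality: for $t>1$ and measurable $V$,
\[
 \int_V(\Mcal P)^{1/t}\dd x\le C|V|^{1-1/t}\|P\|_{\Lrm^1}^{1/t}.
\]

\noindent(T2) For every test map $\phi$ and every $\Lambda>0$ there is a test map $\tilde\phi$ with $|\nabla\tilde\phi|\le C\Lambda$ and $|\{\phi\ne\tilde\phi\}|\le C\Lambda^{-1}\int_{\{|\nabla\phi|>\Lambda/2\}}|\nabla\phi|\dd x$. Here $C$ depends only on the dimensions~\cite{EG,Zha}.

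\smallskip\noindent(T3) On a ball, for $1<t<\infty$ and $k\in\Z$, Ne\v cas's inequality holds~\cite{AG}:
\[
 \|v\|_{\Wrm^{k,t}}\le C\bigl(\|v\|_{\Wrm^{k-1,t}}+\|\nabla v\|_{\Wrm^{k-1,t}}\bigr).
\]

\noindent(T4) Let $1\le p\le q\le dp/(d-1)$ and $(d,p,q)\ne(2,1,2)$. Every $z\in\Wrm^{1,p}(\partial B_1)$ is the trace of some $\bar z\in\Wrm^{1,q}(B_1)$ with $\|\nabla\bar z\|_{\Lrm^q(B_1)}\le C\|\nabla_{\mathrm{tan}}z\|_{\Lrm^p(\partial B_1)}$. This follows from Gagliardo's trace theorem and the Sobolev embedding $\Wrm^{1,p}(\partial B_1)\subset\Wrm^{1-1/q,q}(\partial B_1)$; see~\cite{BrM}, in particular for $p=1$. The embedding fails for the excluded triple.

\section{Rigidity}\label{sc:rigidity}

In this section and the next we fix $\kappa\in(0,1)$ and put $t:=1+\kappa$. Constants depend only on $d$ and $\kappa$.

\subsection{The model map}
Choose $c=c(d)\ge2^d$ such that
\begin{equation}\label{eq:affine}
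 \sup_{400B}|\ell|\le c\fint_B|\ell|\dd x\qquad\text{for all balls $B$ and all affine $\ell\colon\R^d\to\R^d$,}
\end{equation}
and set $R_1:=11c^3$, $R:=14c^5$. Let $n_i:=e_i$ for $1\le i\le d$ and $n_0:=e_1+\dots+e_d$. Take a smooth nonincreasing function $\sigma$ with $\sigma=1$ on $[0,R]$ and $\sigma=0$ on $[2R,\infty)$, and take $\chi\in\Crm_c^\infty(B_{3R})$ with $\chi=1$ on $B_{2R}$. Define
\[
 \Psi(x):=\Bigl(\sigma(|x|)x,\ \tfrac12\chi(x)(n_0\cdot x)^2,\dots,\tfrac12\chi(x)(n_d\cdot x)^2\Bigr)\in\R^{2d+1}.
\]
The first $d$ components mark the core, and the others record the position inside it. Accordingly, we write $A\in\R^{(2d+1)\times d}$ as a $(d\times d)$-block $A'$ followed by rows $a_0,\dots,a_d$, and put
\begin{align*}
 S(A)&:=I-A', & \lambda(A)&:=\min_{|\tau|=1}\tau\cdot S(A)\tau,\\
 \xi(A)&:=(a_1\cdot e_1,\dots,a_d\cdot e_d), & E(A)&:=\bigl(a_i-(n_i\cdot\xi(A))n_i\bigr)_{i=0}^d.
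\end{align*}
Both $\lambda$ and $\xi$ are $1$-Lipschitz. Finally, let
\[
 K:=\nabla\Psi(\R^d)\cup\{|A|\le\tfrac14\},\qquad K_1:=\nabla\Psi(\overline{B_1}),\qquad P(A):=\dist(A,K).
\]

For $y\ne0$ we have $S(\nabla\Psi(y))=(1-\sigma(|y|))I+|\sigma'(|y|)|\,y\otimes y/|y|$. Hence $\lambda\ge0$ on $K$, and therefore $\det S\ge\lambda^d$ on $K$. Moreover, every $Y\in K$ satisfies at least one of the following:
\begin{itemize}
\item[(a)] $\lambda(Y)\ge3/4$;
\item[(b)] $Y=\nabla\Psi(y)$ with $|y|\le2R$. In this case $\xi(Y)=y$ and $E(Y)=0$, and $S(Y)=0$ if $|y|\le R$.
\end{itemize}
Put $\Lambda_0:=2(1+\max_{Y\in K}|Y|)$, and let $L_0\ge\Lambda_0$ be a bound for the gradients produced by (T2) with $\Lambda=\Lambda_0$.

\begin{lemma}\label{lem:pointwise}
Let $|A|\le L_0$. Put $\iota:=1$ if $\lambda(A)\ge1/2$, and $\iota:=0$ otherwise. Then:
\begin{itemize}
\item[(i)] $\min\{\det S(A),\lambda(A)\}\ge C^{-1}\iota-CP(A)$;
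\item[(ii)] $|E(A)|\le C(\iota+P(A))$;
\item[(iii)] $|S(A)|\le C(\iota+P(A))$ if $|\xi(A)|\le R-1$;
\item[(iv)] $\dist(A,K_1)\le C(\iota+P(A))$ if $|\xi(A)|\le1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
All the functions involved are bounded and Lipschitz on $\{|A|\le L_0\}$, so we may assume $P(A)<1/8$. Let $Y\in K$ be closest to $A$. Then $\lambda(Y)\ge\frac38\iota$ and $\det S(Y)\ge\lambda(Y)^d$, which gives (i). For the other assertions we may also assume $\iota=0$. Then $\lambda(Y)<5/8$, so (b) holds with $|y-\xi(A)|<1/8$. Thus $E(Y)=0$. Under the hypothesis of (iii) we get $S(Y)=0$, and under that of (iv) we get $Y\in K_1$.
\end{proof}

\subsection{Local rigidity}
For the rest of this section, $\phi=(w,z_0,\dots,z_d)$ is a test map with values in $\R^d\times\R^{d+1}$ and $|\nabla\phi|\le L_0$. We write $S,\xi,E,P$ also for the compositions with $\nabla\phi$, and define
\[
 U:=\{\lambda(\nabla\phi)\ge\tfrac12\},\qquad \pi(B):=\fint_BP\dd x,\qquad \omega(B):=\fint_B(\ONE_U+P)\dd x.
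\]
All statements below are invariant under the rescalings $\phi\mapsto r^{-1}\phi(x_0+r\,\cdot\,)$.

\begin{lemma}[Linear rigidity]\label{lem:linear}
For every ball $B$ there is a map $\ell_B(x)=a+bx$, with $a\in\R^d$ and $b\in\R$, such that $\fint_B|\xi-\ell_B|^t\dd x\le C\omega(B)$.
\end{lemma}

\begin{proof}
Let $B=B_1$. Write $E^i_j$ for the $j$th entry of the $i$th row of $E$, and put $\bar\xi:=\sum_k\xi_k$. For $1\le i,j\le d$ with $i\ne j$ we have $\partial_iz_i=\xi_i$, $\partial_jz_i=E^i_j$ and $\partial_iz_0=\bar\xi+E^0_i$. Since mixed derivatives commute,
\begin{equation}\label{eq:curl}
 \partial_j\xi_i=\partial_iE^i_j,\qquad \partial_i\bar\xi-\partial_j\bar\xi=\partial_jE^0_i-\partial_iE^0_j.
\end{equation}
So $\partial_j\xi_i$ and $\partial_i\xi_i-\partial_j\xi_j$ are linear combinations of first derivatives of $E$. Because
\[
 \partial_i^2\xi_i=\partial_i(\partial_i\xi_i-\partial_j\xi_j)+\partial_j(\partial_i\xi_j),
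\]
every second derivative of $\xi$ is a linear combination of second derivatives of $E$. Two applications of (T3) yield
\[
 \|\xi\|_{\Lrm^t}\le C\bigl(\|\xi\|_{\Wrm^{-1,t}}+\|E\|_{\Lrm^t}\bigr)
\]
for every pair $(\xi,E)$ that satisfies~\eqref{eq:curl}. The solutions of~\eqref{eq:curl} with $E=0$ are exactly the maps $a+bx$. As $\Lrm^t$ embeds compactly into $\Wrm^{-1,t}$, the usual contradiction argument gives $\inf_{a,b}\|\xi-a-bx\|_{\Lrm^t}\le C\|E\|_{\Lrm^t}$. Finally, $E$ is bounded, so $|E|^t\le C(\ONE_U+P)$ by Lemma~\ref{lem:pointwise}(ii).
\end{proof}

The next lemma shows that a small amount of $U$ inside the core must be paid for by~$P$.

\begin{lemma}[Small inclusions]\label{lem:epsreg}
There is $\eps_0\in(0,1)$ such that $\omega(B)\le\eps_0$ and $\fint_B|\xi|\dd x\le R_1$ imply
\[
 \omega(\tfrac12B)+\fint_{\frac12B}|S|\dd x\le C\pi(B).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:linear} we may take $\eps_0$ so small that, for every ball $B'$,
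\begin{equation}\label{eq:one}
 \omega(B')\le2^d\eps_0\qquad\text{implies}\qquad\fint_{B'}|\xi-\ell_{B'}|\dd x\le1.
\end{equation}
Let $B=B_1$ and put $y(s):=|U\cap B_s|+\int_{B_1}P\dd x$ for $1/2\le s\le1$. By~\eqref{eq:one} and~\eqref{eq:affine}, we have $|\ell_{B_s}|\le c(2^dR_1+1)\le R-2$ on $B_s$. Lemma~\ref{lem:linear} and Chebyshev's inequality then give $|B_s\cap\{|\xi|>R-1\}|\le Cy(s)$. Hence, by Lemma~\ref{lem:pointwise}(iii),
\begin{equation}\label{eq:S}
 \int_{B_s}|S|\dd x\le Cy(s).
\end{equation}

Let $v(x):=x-w(x)-v_0$, with the constant $v_0$ chosen so that $v$ has mean zero on $B_s$. Then $\nabla v=S$, and $\|v\|_{\Lrm^1(B_s)}\le Cy(s)$ by Poincar\'e's inequality. Since $\nabla v$ is bounded, it follows that $\|v\|_{\Lrm^\infty(B_s)}\le Cy(s)^\alpha$ with $\alpha:=1/(d+1)$.

For $1/2\le s'<s$ take a cut-off function $\eta$ between $B_{s'}$ and $B_s$. The rows of $\cof\nabla v$ are divergence-free and $|\cof S|\le C|S|$, so
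\[
 \int\eta\det S\dd x\le C\int|v|\,|S|\,|\nabla\eta|\dd x\le\frac{C}{s-s'}\,y(s)^{1+\alpha}.
\]
By Lemma~\ref{lem:pointwise}(i), the numbers $y_k:=y(\frac12+2^{-k-1})$ therefore satisfy
\[
 y_{k+1}\le C2^ky_k^{1+\alpha}+C\pi(B).
\]
If for some $k$ the second term on the right is at least as large as the first, then $y(1/2)\le y_{k+1}\le2C\pi(B)$. Otherwise $y_{k+1}\le2C2^ky_k^{1+\alpha}$ for all $k$. As $y_0\le|B_1|\eps_0$, this forces $y_k\to0$ when $\eps_0$ is small, and so $y(1/2)=0$. In both cases we conclude with~\eqref{eq:S}.
\end{proof}

\subsection{Unique continuation}
We now pass from a ball to a larger one. This rests on the monotonicity of $x-w(x)$ when $P=0$.

\begin{lemma}[Unique continuation]\label{lem:continuation}
There is $\delta_0>0$ such that $\omega(B)\le\eps_0$, $\fint_B|\xi|\dd x\le8$ and $\pi(200B)\le\delta_0$ imply $\omega(50B)\le C\pi(200B)$.
\end{lemma}

\begin{proof}
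By Lemma~\ref{lem:epsreg} it suffices to show that, for small $\delta_0$,
\begin{equation}\label{eq:claim}
 \omega(100B)\le\eps_0\qquad\text{and}\qquad\fint_{100B}|\xi|\dd x\le R_1.
\end{equation}
Suppose not. Then there are maps $\phi_j$ that satisfy the first two hypotheses with $B=B_1$, have $\pi_j(B_{200})\to0$, and violate~\eqref{eq:claim}. We pass to subsequences without mention.

\step{Step 1: The limit.} The maps $x-w_j(x)+w_j(0)$ converge uniformly on $B_{200}$ to a Lipschitz map $v$, and $S_j\overset*\rightharpoonup\nabla v$ in $\Lrm^\infty$. By Lemma~\ref{lem:pointwise}(i),
\begin{equation}\label{eq:tau}
 \limsup_{j\to\infty}|U_j\cap F|\le C\int_F\tau\cdot\nabla v\,\tau\dd x
\end{equation}
for all measurable $F\subset B_{200}$ and all unit vectors $\tau$. In particular $\tau\cdot\nabla v\,\tau\ge0$ almost everywhere, so $(v(x)-v(y))\cdot(x-y)\ge0$ on $B_{200}$.

By Lemma~\ref{lem:epsreg}, $v=0$ on $B_{1/2}$. Let $s\in[1/2,150]$ be maximal with $v=0$ on $B_s$. Then $\omega_j(B_s)\to0$ by~\eqref{eq:tau}. By Lemma~\ref{lem:linear}, $\xi_j$ converges in $\Lrm^1(B_s)$ to an affine map $\ell$. We have $\fint_{B_{1/2}}|\ell|\dd x\le8\cdot2^d$, and thus $|\ell|\le8c^2$ on $B_{200}$. If $s=150$, then~\eqref{eq:claim} holds for large $j$, a contradiction. Hence $s<150$.

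\step{Step 2: Continuation across $\partial B_s$.} Fix $x_0\in\partial B_s$ and a unit vector $\tau\perp x_0$. Let $h:=|x-x_0|$ be small. The points $y_\pm:=x_0\pm\sqrt h\,\tau-hx_0/s^2$ lie in $\overline{B_s}$, so $v(x)\cdot(x-y_\pm)\ge0$. Together with $|v(x)|\le Ch$, this gives
\[
 |\tau\cdot v(x)|\le Ch^{3/2}.
\]
For $B':=B(x_0,r)$, the divergence theorem and~\eqref{eq:tau} now yield $\limsup_j\omega_j(B')\le C\sqrt r$. Fix $r<1/2$ so small that $\omega_j(B')\le\eps_0$ for large $j$.

The set $B'\cap B_s$ contains a ball $B''$ of radius $r/2$, on which $\xi_j\to\ell$ in $\Lrm^1$. Let $\ell'_j$ be the map of Lemma~\ref{lem:linear} for $\phi_j$ and $B'$. By~\eqref{eq:one}, we have $\fint_{B''}|\ell_j'|\dd x\le8c^2+1+2^d$ for large $j$. Hence $|\ell_j'|\le10c^3$ on $B'$, and $\fint_{B'}|\xi_j|\dd x\le R_1$. Lemma~\ref{lem:epsreg} thus applies on $B'$ and shows that $S_j\to0$ in $\Lrm^1(\frac12B')$. So $v=0$ near $x_0$. As $x_0\in\partial B_s$ was arbitrary, this contradicts the maximality of $s$.
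\end{proof}

\section{Localized null Lagrangians}\label{sc:local}

\subsection{Equidistribution}
A \textbf{profile} is a Lipschitz function $g\colon\R^d\to\R$ with support in $\overline{B_{1/2}}$ and $\int g\dd x=0$. Note that $|g|\le\Lip(g)$. For $A\in\R^{(2d+1)\times d}$ put
\[
 \hat g(A):=g(\xi(A))\bigl(1-8\dist(A,K_1)\bigr)^+,\qquad
 \vartheta(A):=\min\{1,(4|A|-1)^+\}.
\]
If $\hat g(A)\ne0$, then $|\xi(A)|\le1/2$ and $\lambda(A)\le1/8$. In view of (a) and (b),
\begin{equation}\label{eq:ghat}
 \hat g(\nabla\Psi(y))=g(y)\quad\text{for all }y\in\R^d,\qquad \hat g(A)=0\quad\text{for }|A|\le\tfrac14.
\end{equation}

\begin{proposition}[Equidistribution]\label{prop:equi}
For every profile $g$, every $\eps\in(0,1]$ and every test map $\phi$ with values in $\R^{2d+1}$,
\[
 \biggl|\int\hat g(\nabla\phi)\dd x\biggr|\le\Lip(g)\int\bigl(\eps\,\vartheta(\nabla\phi)+C\eps^{-\kappa}P(\nabla\phi)\bigr)\dd x.
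\]
\end{proposition}

\begin{proof}
We may assume $\Lip(g)=1$. Since $|A|\le CP(A)$ for $|A|>\Lambda_0/2$, the truncation (T2) changes $\phi$ only on a set of measure at most $C\int P(\nabla\phi)\dd x$. The functions $\hat g$ and $\vartheta$ are bounded, and so is $P(\nabla\tilde\phi)$. We may therefore assume $|\nabla\phi|\le L_0$ and use the notation of Section~\ref{sc:rigidity}.

Let $\delta<\min\{\delta_0,\eps_0\}$ be a small constant and put $X:=\{\hat g(\nabla\phi)\ne0\}$. Let $X'$ be the set of all $x\in X$ that are Lebesgue points of $\ONE_U$ and $\xi$ and satisfy $\Mcal P(x)\le\delta$. By (T1),
\begin{equation}\label{eq:bad}
 |X\setminus X'|\le C\|P\|_{\Lrm^1}.
\end{equation}

\step{Step 1: A stopping radius.} Fix $x\in X'$. Call $r>0$ admissible if $\omega(B(x,r))\le\eps_0$ and $\fint_{B(x,r)}|\xi|\dd y\le8$. Small radii are admissible, since $x\notin U$ and $|\xi(x)|\le1/2$. Large radii are not, since $U$ contains the complement of the support of $\phi$. By continuity there is a largest admissible radius $r_x$. Put $B:=B(x,r_x)$ and $\pi_x:=\pi(200B)\le\delta$.

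Lemmas~\ref{lem:continuation} and~\ref{lem:linear} give, with $\ell_x:=\ell_{50B}$,
\begin{equation}\label{eq:close}
 \omega(50B)\le C\pi_x,\qquad\fint_{50B}|\xi-\ell_x|\dd y\le C\pi_x^{1/t}.
\end{equation}
If $\delta$ is small, then $\omega(B(x,r))<\min\{\eps_0,1/2\}$ for $r_x\le r\le50r_x$, and $\fint_B|\xi-\ell_x|\dd y\le1$. The maximality of $r_x$ thus forces $\fint_B|\xi|\dd y=8$. Writing $\ell_x(y)=a+b(y-x)/r_x$, we obtain $|a|\le9$ and $|a|+|b|\ge7$.

If $|b|\ge1$, put $B^x:=10B$. This ball contains $\{|\ell_x|<1\}$. If $|b|<1$, put $B^x:=B$. Then $|\ell_x|\ge7-6|b|>1$ on $5B^x$. In both cases $5B^x\subset50B$, and the set $F^x:=5B^x\cap\{|\ell_x|<1\}$ is either empty or the full preimage of $B_1$ under $\ell_x$. It satisfies
\begin{equation}\label{eq:cancel}
 F^x\subset B^x,\qquad\int_{F^x}g(\ell_x)\dd y=0.
\end{equation}

By Lemma~\ref{lem:pointwise}(iv) we have $|\hat g(\nabla\phi)-g(\ell_x)|\le|\xi-\ell_x|+C(\ONE_U+P)$. Moreover, $|\xi-\ell_x|\ge1/2$ on $X\cap(5B^x\setminus F^x)$. Hence~\eqref{eq:close} and~\eqref{eq:cancel} imply
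\begin{equation}\label{eq:oneball}
 \biggl|\int_{F^x}\hat g(\nabla\phi)\dd y\biggr|+\bigl|X\cap(5B^x\setminus F^x)\bigr|\le C|B^x|\,\pi_x^{1/t}\le C\int_{B^x}(\Mcal P)^{1/t}\dd y.
\end{equation}
The last step uses $\pi_x\le C\Mcal P$ on $B^x$.

\step{Step 2: Covering.} At least half of $B^x$ lies outside $U$, where $|\nabla\phi|>1/2$ and hence $\vartheta(\nabla\phi)=1$. In particular the radii are bounded. By the Vitali covering lemma there are disjoint balls $B^{x_i}$ such that the balls $5B^{x_i}$ cover $X'$. Their union $V$ satisfies $|V|\le2\int\vartheta(\nabla\phi)\dd x$.

The sets $F^{x_i}$ are disjoint, and every point of $X'$ outside their union lies in some $5B^{x_i}\setminus F^{x_i}$. Summing~\eqref{eq:oneball} and using~\eqref{eq:bad} and (T1), we get
\[
 \biggl|\int\hat g(\nabla\phi)\dd x\biggr|\le C\|P\|_{\Lrm^1}+C\biggl(\int\vartheta(\nabla\phi)\dd x\biggr)^{1-1/t}\|P\|_{\Lrm^1}^{1/t}.
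\]
Since $t-1=\kappa$, Young's inequality finishes the proof.
\end{proof}

\subsection{Arrays}
We need copies of $\Psi$ whose cores overlap, and we place them in different components. Let $\Gamma:=(4d)^{-1}\Z^d$ and $R_*:=3R$. For $Z\subset\Gamma$ put $Z_*:=\{\dist(\,\cdot\,,Z)<R_*\}$.

\begin{proposition}[Localized null Lagrangians]\label{prop:array}
There are $M=M(d)$ and maps $\Phi_Z\in\Crm^\infty(\R^d;\R^M)$, $Z\subset\Gamma$, with support in $Z_*$, with $|\Phi_Z|+|\nabla\Phi_Z|\le C$ and $\Phi_{\{0\}}(0)=0$, such that the following holds. For every profile $g$ and every $\eps\in(0,1]$ there is a function $H=H_{g,\eps}\colon\R^{M\times d}\to\R$ with these properties:
\begin{itemize}
\item[(H1)] $H$ is quasiconvex at zero.
\item[(H2)] $H(A)=0$ for $|A|\le1/4$, and $\Lip(H)\le C\eps^{-\kappa}\Lip(g)$.
\item[(H3)] For all $Z\subset\Gamma$ and $x\in\R^d$,
\[
 H(\nabla\Phi_Z(x))\le\sum_{l\in Z}g(x-l)+C\eps\Lip(g)\ONE_{Z_*}(x).
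\]
\end{itemize}
\end{proposition}

\begin{proof}
Choose an integer $N>24dR$ and split $\Gamma$ into the $N^d$ cosets $\Gamma_\nu$ of $N\Gamma$. Let $M:=(2d+1)N^d$, and let the $\nu$th block of $\Phi_Z(x)$ be $\sum_{l\in Z\cap\Gamma_\nu}\Psi(x-l)$. The terms of this sum have disjoint supports.

Let $H$ be the sum, over all blocks, of the function $\hat g+\Lip(g)(\eps\vartheta+C\eps^{-\kappa}P)$, with $C$ from Proposition~\ref{prop:equi}. That proposition gives (H1). Properties (H2) and (H3) follow from~\eqref{eq:ghat}, because $P$ vanishes on $K$ and $\vartheta$ vanishes on $\{|A|\le1/4\}$.
\end{proof}

\section{Lower semicontinuity and its failure}\label{sc:lsc}

\subsection{Lower semicontinuity up to the endpoint}
As in~\cite{Mal94,Kri97}, we extend traces from well-chosen spheres. At the endpoint a single sphere does not give a small error. We use many small spheres instead, on which the limiting energy is evenly distributed after a blow-up.

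\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Lowering $p$ if necessary, we may assume $p\le q$.

\step{Step 1: Cutting off in a thin layer.} Let $0<r<1/4$, let $\{y_i\}$ be a maximal $r/2$-separated subset of $\partial B_1$, and put $B^i:=B(y_i,r)$. There are at most $Cr^{1-d}$ of these balls, and they cover the shell $\{1\le|y|\le1+r/2\}$. They can be split into at most $C(d)$ families, in each of which the balls $2B^i$ are disjoint. For $z\in\Wrm^{1,q}(B_2;\R^m)$ put
\[
 N(z):=\max_i\biggl[\biggl(\fint_{2B^i}|\nabla z|^p\dd y\biggr)^{1/p}+\frac1r\fint_{2B^i}|z|\dd y\biggr].
\]

For a given $i$, Fubini's theorem provides a concentric ball $\tilde B^i$ with $B^i\subset\tilde B^i\subset2B^i$ such that the trace of $z$ on $\partial\tilde B^i$ lies in $\Wrm^{1,p}$ and $\fint_{\partial\tilde B^i}|\nabla_{\mathrm{tan}}z|^p\le CN(z)^p$. Replace $z$ in $\tilde B^i$ by the rescaled extension from (T4). The new map $z'$ lies in $\Wrm^{1,q}$ and satisfies
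\[
 \fint_{\tilde B^i}|\nabla z'|^q\dd y\le CN(z)^q.
\]
If we do this for all balls of one family, then $N$ increases at most by a constant factor. This follows from H\"older's inequality and from Poincar\'e's inequality for $z'-z$ on each $\tilde B^i$.

Treat the families one after the other. Call the result $\tilde z$, and let $O$ be the union of all the $\tilde B^i$. Then $\tilde z=z$ outside $O$, $|O|\le Cr$ and $N(\tilde z)\le CN(z)$. Almost everywhere in $O$, the gradient $\nabla\tilde z$ is that of the last replacement made there. Hence $\int_O|\nabla\tilde z|^q\dd y\le CrN(z)^q$. Poincar\'e's inequality on the $B^i$ then gives $r^{-q}\sum_i\int_{B^i}|\tilde z|^q\dd y\le CrN(z)^q$.

Let $\eta$ be a cut-off function between $B_1$ and $B_{1+r/2}$. We test the quasiconvexity of $f$ on $B_{1+r/2}$ with $\eta\tilde z$ and use~\eqref{eq:growth}. For every $A\in\R^{m\times d}$ this yields
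\begin{equation}\label{eq:glue}
 |B_1|f(A)\le\int_{B_1}f(A+\nabla z)\dd y+Cr\bigl(1+|A|^q+N(z)^q\bigr).
\end{equation}

\step{Step 2: Blow-up.} We may assume that the lower limit in~\eqref{eq:lsc} is a finite limit, and that $f(\nabla u_j)\mathcal L^d\overset*\rightharpoonup\nu$ and $|\nabla u_j|^p\mathcal L^d\overset*\rightharpoonup\mu$ as measures in $\Omega$. At almost every $x_0\in\Omega$ the density $\frac{\mathrm d\nu}{\mathrm d\mathcal L^d}(x_0)$ exists, and there are $\mu_0<\infty$ and an affine map $a$ with gradient $A:=\nabla u(x_0)$ such that
\[
 |\mu-\mu_0\mathcal L^d|(B(x_0,\rho))=o(\rho^d),\qquad\fint_{B(x_0,\rho)}|u-a|\dd x=o(\rho)
\]
as $\rho\to0$; see~\cite{AFP}.

Fix $r$. If $\rho$ is small and then $j$ is large, the map $z(y):=\rho^{-1}(u_j-a)(x_0+\rho y)$ satisfies $N(z)\le C(1+\mu_0^{1/p}+|A|)$, with $C$ independent of $r$. Insert $z$ into~\eqref{eq:glue}, and let $j\to\infty$, $\rho\to0$ and $r\to0$ in this order. We obtain $f(\nabla u(x_0))\le\frac{\mathrm d\nu}{\mathrm d\mathcal L^d}(x_0)$. Integration over $\Omega$ gives~\eqref{eq:lsc}.
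\end{proof}

\subsection{Failure above the endpoint}
Both counterexamples use the scales
\[
 \theta_k:=\frac1{k_0+k},\qquad\rho_0:=1,\qquad\rho_{k+1}:=\theta_k\rho_k\qquad(k\ge0),
\]
where $k_0\ge2$ is a large integer. Constants denoted by $C$ do not depend on $k_0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Increasing $p$ slightly, we may assume $p>1$. Choose $s$ and $\kappa\in(0,1)$ with
\[
 \frac{dp}{d-1}<s<s\Bigl(1+\frac{2\kappa}d\Bigr)<q,
\]
and put $G_k:=\rho_k^{-d/s}$, $L:=2d+6$ and $m_0:=(L+1)M$. It suffices to treat $m=m_0$, since $f$ may be taken independent of any further rows.

We split $A\in\R^{m\times d}$ into blocks $A^{(0)},\dots,A^{(L-1)},A^{(*)}\in\R^{M\times d}$ and write $A^{(k)}$ for $A^{(k\bmod L)}$. Fix a Lipschitz function $\beta\colon\R^d\to[0,1]$, $\beta\not\equiv0$, with support in $B_{1/4}$.

\step{Step 1: The cascade.} Define
\[
 g_k:=\theta_k^{-d}\beta(\,\cdot\,/\theta_k)-\beta,\qquad H_k:=H_{g_k,\theta_k^{d+3}},\qquad h_k(A):=\rho_k^{-d}H_k(A^{(k)}/G_k).
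\]
Each $g_k$ is a profile with $\Lip(g_k)\le C\theta_k^{-d-1}$, so $\Lip(H_k)\le C\theta_k^{-2d-4}$.

Let $\Phi:=\Phi_{\{0\}}$ and $D_k:=B(0,R_*\rho_k)$. With a smooth cut-off function $\eta$ between $B_1$ and $B_2$, put
\[
 \phi_k(x):=G_k\rho_k\Bigl(1-\eta\Bigl(\frac{x}{R_*\rho_{k+L}}\Bigr)\Bigr)\Phi\Bigl(\frac x{\rho_k}\Bigr).
\]
Then $\phi_k$ vanishes outside $D_k\setminus D_{k+L}$, and $\nabla\phi_k=G_k\nabla\Phi(\,\cdot\,/\rho_k)$ outside $2D_{k+L}$. Since $\Phi(0)=0$, we also have $|\nabla\phi_k|\le CG_k$. For $J\ge1$ let $V_J:=\sum_{k<J}\phi_k$, where $\phi_k$ is placed in the block $k\bmod L$. As $p<s$,
\begin{equation}\label{eq:Lp}
 \|\nabla V_J\|_{\Lrm^p}\le C\sum_k\rho_k^{d/p-d/s}\le C.
\end{equation}

For large $k_0$ the ratios $G_{k+1}/G_k$ are so large that $\sum_{i<k}|\nabla\phi_i|\le G_k/4$. By (H2), $h_k(\nabla V_J)$ then vanishes identically if $k\ge J$, and it vanishes outside $D_k$ if $k<J$.

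Let $k<J$. The maps $\phi_i$ with $i\le k-L$ vanish on $D_k$, so
\[
 \bigl|(\nabla V_J)^{(k)}-G_k\nabla\Phi(\,\cdot\,/\rho_k)\bigr|\le C\sum_{i\ge k+L}G_i\ONE_{2D_i}\qquad\text{on }D_k.
\]
Hence (H2) and (H3) give, on all of $\R^d$,
\[
 h_k(\nabla V_J)\le\rho_{k+1}^{-d}\beta(\,\cdot\,/\rho_{k+1})-\rho_k^{-d}\beta(\,\cdot\,/\rho_k)+r_k,
\]
where
\[
 r_k:=C\rho_k^{-d}\biggl(\theta_k^2\ONE_{D_k}+\theta_k^{-2d-4}\sum_{i\ge k+L}\frac{G_i}{G_k}\ONE_{2D_i}\biggr).
\]
Because $d-d/s>1$, we have $(G_i/G_k)(\rho_i/\rho_k)^d\le\rho_i/\rho_k\le\theta_k^{i-k}$ for $i\ge k$. The choice of $L$ therefore yields $\int r_k\dd x\le C\theta_k^2$. Summing over $k$, we obtain
\begin{equation}\label{eq:cascade}
 \sum_{k\ge0}h_k(\nabla V_J)\le-\beta+\rho_J^{-d}\beta(\,\cdot\,/\rho_J)+r_\infty,\qquad r_\infty:=\sum_{k\ge0}r_k,
\end{equation}
with $\int r_\infty\dd x\le C/k_0$. We take $k_0$ so large that $\int r_\infty\dd x\le\frac12\int\beta\dd x$.

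\step{Step 2: The tube.} Let $\gamma:=e_1/(4d)$ and $Z:=\{0,\gamma,2\gamma,\dots\}$. The function $g_*:=\beta(\,\cdot-\gamma)-\beta$ is a profile, and $\sum_{l\in Z}g_*(\,\cdot-l)=-\beta$. Define
\[
 h^*_J(A):=\rho_J^{-d}H_{g_*,\rho_J^2}(A^{(*)}/G_J),\qquad W_J(x):=G_J\rho_J\Phi_Z(x/\rho_J),
\]
with $W_J$ placed in the block $*$. This map is supported in the tube $\Sigma_J:=\rho_JZ_*$, and $|\nabla W_J|\le CG_J$. By (H3),
\[
 h_J^*(\nabla W_J)\le-\rho_J^{-d}\beta(\,\cdot\,/\rho_J)+C\rho_J^{2-d}\ONE_{\Sigma_J}.
\]
By (H2) we have $|h^*_J(A)|\le C\rho_J^{-2\kappa}G_J^{s-1}|A|\le CG_J^{q-1}|A|$. Enlarging $k_0$ once more, we also have $h^*_{J'}(\nabla W_J)=0$ for $J'>J$. From now on $k_0$ is fixed.

The condition $s>dp/(d-1)$ means that
\begin{equation}\label{eq:thin}
 G_J^p\rho_J^{d-1}\to0\qquad\text{as }J\to\infty.
\end{equation}
In particular $G_J\rho_J^{d-1}\to0$. So we can choose inductively an infinite set $\Jcal\subset\N$ so sparse that
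\[
 G_J\rho_J^{d-1}\sum_{J'\in\Jcal,\,J'<J}G_{J'}^{q-1}\to0\qquad\text{as $J\to\infty$ in $\Jcal$.}
\]
For $J\in\Jcal$ it follows that
\begin{equation}\label{eq:tube}
 \sum_{J'\in\Jcal}h^*_{J'}(\nabla W_J)\le-\rho_J^{-d}\beta(\,\cdot\,/\rho_J)+c_J\ONE_{\Sigma_J},
\end{equation}
with constants $c_J\ge0$ such that $c_J\rho_J^{d-1}\to0$.

\step{Step 3: The integrand.} Put
\[
 h:=\sum_{k\ge0}h_k+\sum_{J\in\Jcal}h_J^*,\qquad f:=1+Q\bigl(\max\{h,-1\}\bigr).
\]
The terms $h_k(A)$ and $h_k^*(A)$ vanish unless $G_k<4|A|$. Hence the sums are locally finite, and $h$ is quasiconvex at zero by (H1).

We have $|h_k(A)|\le C\theta_k^{-2d-4}G_k^{s-1}|A|$, and $G_k$ grows faster than any power of $k$. So $|h_k(A)|$, like $|h_k^*(A)|$, is bounded by a fixed multiple of $G_k^{q-1}|A|$. Summing over the $k$ with $G_k<4|A|$ shows that $|h(A)|$ is bounded by a multiple of $|A|^q$. Thus $f$ is quasiconvex and satisfies~\eqref{eq:growth}. By~\eqref{eq:envelope},
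\[
 f(0)=1.
\]

\step{Step 4: The sequence.} For large $j$ choose points $x_1,\dots,x_{n_j}$ such that the balls $B(x_i,R_*/j)$ are disjoint and contained in $\Omega$, and such that no two of the $x_i$ lie on a line parallel to $e_1$. This can be done with $n_j\ge c_\Omega j^d$ for some $c_\Omega>0$. With $J=J(j)\in\Jcal$ to be chosen, let
\[
 u_j(x):=\frac1j\sum_{i=1}^{n_j}(V_J+W_J)(j(x-x_i)).
\]
This map is smooth on $\R^d$.

For fixed $j$ and large $J$, the tubes $x_i+\Sigma_J/j$ are disjoint, and their union meets $\Omega$ in a set of measure $O(\rho_J^{d-1})$. By~\eqref{eq:thin} and the property of $c_J$, we can choose $J$ so large that $c_J$ times this measure is at most $1/j$, and that the $*$-block of $u_j$ has norm at most $1/j$ in $\Wrm^{1,p}(\Omega)$. By~\eqref{eq:Lp} and Poincar\'e's inequality, the other blocks are bounded in $\Wrm^{1,p}$ and are $O(1/j)$ in $\Lrm^p$. Hence $u_j\rightharpoonup0$ in $\Wrm^{1,p}(\Omega;\R^m)$.

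The two sums in $h$ depend on different blocks and vanish at zero. The cascades have disjoint supports, and so do the tubes. We may therefore add~\eqref{eq:cascade} and~\eqref{eq:tube} over all $i$. The terms with $\rho_J^{-d}$ cancel, and we are left with
\[
 h(\nabla u_j(x))\le\sum_{i=1}^{n_j}\bigl(-\beta+r_\infty+c_J\ONE_{\Sigma_J}\bigr)(j(x-x_i)).
\]
The right-hand side is at least $-1$, so it also bounds $f(\nabla u_j)-1$ from above. Consequently,
\[
 \int_\Omega f(\nabla u_j)\dd x\le|\Omega|-\frac{c_\Omega}2\int\beta\dd x+\frac1j.
\]
Since $f(0)=1$, the proof is complete.
\end{proof}

\subsection{The singular part}
For Theorem~\ref{thm:singular} we run the cascade in the opposite direction and around a hyperplane. It then removes energy from a thin transition layer.

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
After a translation we may assume $0\in\Omega$. Fix $s\in(1,q)$, $\kappa:=1/2$, and an integer $L$ with $L\min\{1/s,1-1/s\}\ge6$. Put $G_k:=\rho_k^{-1/s}$ and $m:=LM+1$. A matrix $A\in\R^{m\times d}$ now consists of blocks $A^{(0)},\dots,A^{(L-1)}$, indexed modulo $L$ as before, and a last row $A^{(*)}$.

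Take $\beta\in\Crm_c^\infty((-\frac14,\frac14))$ with $\beta\ge0$ and $\int\beta=1$, and let $Z:=\Gamma\cap\{x_d=0\}$. The translates by $Z$ of $\zeta(x):=\prod_{i<d}(1-4d|x_i|)^+$ sum to $1$. Define
\[
 g_k(x):=\zeta(x)\bigl(\beta(x_d)-\theta_k^{-1}\beta(x_d/\theta_k)\bigr),\qquad
 h_k(A):=\rho_k^{-1}H_{g_k,\theta_k^4}(A^{(k)}/G_k).
\]
Each $g_k$ is a profile with $\Lip(g_k)\le C\theta_k^{-2}$, so $\Lip(H_{g_k,\theta_k^4})\le C\theta_k^{-4}$. Let
\[
 h(A):=|A^{(*)}|+\sum_{k\ge0}h_k(A),\qquad f:=Q(h^+).
\]
As in Step~3 above, $f$ is quasiconvex and satisfies~\eqref{eq:growth}. The sum $\sum_kh_k$ is quasiconvex at zero and does not depend on the last row. Hence~\eqref{eq:envelope} and Jensen's inequality give $f(a\,e_m\otimes e_d)=a$ for all $a\ge0$, and so $f^\infty(e_m\otimes e_d)=1$.

Let $\phi_k(x):=G_k\rho_k\Phi_Z(x/\rho_k)$, placed in the block $k\bmod L$. It is supported in the slab $D_k:=\{|x_d|<R_*\rho_k\}$. Put $V_J:=\sum_{k<J}\phi_k$. For large $k_0$ we again find that $h_k(\nabla V_J)$ vanishes identically if $k\ge J$, and outside $D_k$ if $k<J$.

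For $k<J$ we have on $D_k$
\[
 \bigl|(\nabla V_J)^{(k)}-G_k\nabla\Phi_Z(\,\cdot\,/\rho_k)\bigr|\le C\theta_k^{L/s}G_k+C\sum_{i\ge k+L}G_i\ONE_{D_i},
\]
where the first term accounts for the levels $i\le k-L$. By (H2) and (H3),
\[
 h_k(\nabla V_J(x))\le\rho_k^{-1}\beta(x_d/\rho_k)-\rho_{k+1}^{-1}\beta(x_d/\rho_{k+1})+r_k(x_d).
\]
Here $r_k\ge0$ does not depend on $J$, and
\[
 \int_\R r_k\dd x_d\le C\theta_k^2+C\theta_k^{-4}\bigl(\theta_k^{L/s}+\theta_k^{L(1-1/s)}\bigr)\le C\theta_k^2.
\]

Now let $u_J:=(V_J,v_J)$ with $v_J(x):=\int_{-\infty}^{x_d/\rho_J}\beta$. Then $|\nabla v_J|=\rho_J^{-1}\beta(x_d/\rho_J)$ cancels the last term of the telescoping sum, and therefore
\[
 0\le f(\nabla u_J(x))\le\beta(x_d)+\sum_{k\ge0}r_k(x_d).
\]
The right-hand side is integrable on $\Omega$ and independent of $J$.

Since $\sum_kG_k\rho_k<\infty$, the maps $V_J$ converge in $\Wrm^{1,1}(\Omega)$ to some $V$. So $u_J$ converges weakly* in $\BV$ to $u:=(V,\ONE_{\{x_d>0\}})$. If $x_d\ne0$, then $\nabla u_J(x)=\nabla u(x)$ for all large $J$. By dominated convergence,
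\[
 \int_\Omega f(\nabla u_J)\dd x\to\int_\Omega f(\nabla u)\dd x<\infty.
\]
On the other hand, $D^su$ is the measure $e_m\otimes e_d\,\mathcal H^{d-1}$ on $\Omega\cap\{x_d=0\}$. The term~\eqref{eq:sing} thus equals $\mathcal H^{d-1}(\Omega\cap\{x_d=0\})$, which is positive and finite.
\end{proof}

\begin{remark}[Coercive integrands]
The sequence in Theorem~\ref{thm:main}(ii) is bounded in $\Wrm^{1,p}$. So the conclusion persists if we add $\delta(1+|A|^2)^{p/2}$ to $f$, with $\delta>0$ small, and $f$ can be taken $p$-coercive. Above the endpoint, the relaxation of such a functional from $\Wrm^{1,q}$ to $\Wrm^{1,p}$, as studied in~\cite{Mar,FMa,Sch,GK}, therefore need not agree with the original functional even on affine maps.
\end{remark}

\begin{remark}[Remaining cases]
We do not know whether~\eqref{eq:lsc} holds for $(d,p,q)=(2,1,2)$, where (T4) fails. The number $m_0$ in our construction is large, and we do not determine the threshold for small targets such as $m=d$. In Theorem~\ref{thm:singular}, $m$ depends on $q$ as well, and $f^\infty$ is taken along fixed directions, as in~\eqref{eq:sing}. The theorem says nothing about the smaller recession function defined by $\liminf_{A'\to A,\,t\to\infty}f(tA')/t$.
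\end{remark}

\end{document}
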